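\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title{Multiple Dirichlet Series for Weyl Groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 11F68, Secondary: 11M32, 11F70, 16T20}
\keywords{multiple Dirichlet series, metaplectic group, Gauss sum, Weyl
groupoid, arithmetic root system}

\begin{abstract}
Over any number field containing the $2n$-th roots of unity, we attach a
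multiple Dirichlet series to each $\Z/n$-valued quadratic form on a lattice
with a basis. We prove that it has a functional equation for every reflection
in the associated Weyl groupoid, and that it continues meromorphically to all
of $\C^r$ when the groupoid is finite. This extends the theory of Weyl group
multiple Dirichlet series from the Cartan--Killing list to Heckenberger's list
of arithmetic root systems. The $p$-parts are those of Sawin, and the main step
is to show that they are permuted by the scattering operator of Kazhdan and
Patterson. Over $\mathbb{F}_q(t)$, with $q\equiv1\bmod 2n$, this proves a
conjecture of Sawin and Whitehead.
\end{abstract}

\maketitle

\section{Introduction}

A Weyl group multiple Dirichlet series is a series in several complex variables
whose coefficients are built from $n$-th order Gauss sums \cite{BBCFH}. Its
$p$-part is a metaplectic Whittaker function. In type A this is the partition
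function of a lattice model found by Brubaker, Bump, Chinta, Friedberg and
Gunnells \cite{ice}. The last section of their paper isolates the identity on
which the analytic theory rests, namely the formula of Kazhdan and Patterson
\cite{KP} for the effect of a simple reflection. The matrix in that formula was
later recognized as the $R$-matrix of a quantum group \cite{BBB}. Starting from
the same formula, Chinta and Gunnells \cite{CG} constructed the series and
proved their continuation for all finite root systems.

Several of the series that matter most for $L$-functions do not belong to a
Weyl group. Examples are those of Friedberg, Hoffstein and Lieman \cite{FHL},
of Diaconu \cite{Dia}, and of Brubaker, Friedberg and Hoffstein \cite{BFH}. In
these cases a functional equation leads from one series to a different one, and
each construction was carried out by hand. A general framework now exists over
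$\mathbb{F}_q(t)$. Following work of Diaconu and Pa\c{s}ol and of Whitehead,
Sawin \cite{Sawin} defined a series for every twisted multiplicativity law.
Sawin and Whitehead \cite{SW} then observed that its symmetries should form the
\emph{Weyl groupoid} that Heckenberger \cite{H1} introduced for Nichols
algebras. They proved the functional equations for two kinds of reflections,
which they call of Dirichlet and of Kubota type, and conjectured that there is
one for every reflection. The finite Weyl groupoids are classified in \cite{H2}.
Besides the simple Lie algebras, the list contains the basic classical Lie
superalgebras and many exceptional cases. Many of these cases involve
reflections of neither type.

The aim of this paper is to construct these series over number fields and to
prove all of their functional equations, including the conjectured ones. It
follows that \emph{every finite Weyl groupoid at roots of unity gives a multiple
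Dirichlet series with meromorphic continuation to $\C^r$} (Theorem
\ref{main}). We use no case analysis.

In Section \ref{sec:series} we define the series and state the main theorem. In
Section \ref{sec:local} we compute the Kazhdan--Patterson operator on all tame
functions on a metaplectic torus. We find a basis that it carries, up to ratios
of Gauss sums, to the corresponding basis for the opposite root. This basis is
what allows all reflections to be treated at once. In Section \ref{sec:kubota}
we put the functional equation of Kubota's Dirichlet series, twisted by an
arbitrary Hecke character, into the form we need. That equation is not new
\cite{KP}.

In Section \ref{sec:ff} we prove the local functional equation by working over
$\mathbb{F}_q(t)$. The idea of an induction that compares the weights of local
and global coefficients is taken from \cite{SW}. In Section \ref{sec:cont} we
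return to number fields. A new feature appears there: a reflection twists the
series by one of Weil's Jacobi sum characters, which over $\mathbb{F}_q(t)$
would only rescale the variables. The continuation then follows from Bochner's
theorem, as in \cite{BBCFH,CG}. Finally, Section \ref{sec:example} gives an
example, the mixed moment of quadratic and cubic $L$-functions.

\section{The Series and the Main Theorem}\label{sec:series}

Fix $n\ge2$, a lattice $Y$ of rank $r$, and a bilinear form
$B:Y\times Y\to\Z/n$. Put $Q(y)=B(y,y)$ and $y\cdot y'=B(y,y')+B(y',y)$. Let $E$
be a basis of $Y$, and write $|y|$ for the sum of the coordinates of $y$ in this
basis.

\begin{definition}
Let $\alpha\in E$ with $a=Q(\alpha)\neq0$. Let $N=N_\alpha$ be the order of the
subgroup $\langle a\rangle$ of $\Z/n$. If $\alpha\cdot y\in\langle a\rangle$, let
$l(y)$ be the least $l\ge0$ with $\alpha\cdot y+la=0$. Otherwise let $l(y)=N-1$.
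Put $y^*=y+l(y)\alpha$. The \emph{reflection} of $E$ in $\alpha$ is the basis
\[ E'=\{-\alpha\}\cup\{\beta^*:\beta\in E,\ \beta\ne\alpha\}. \]
We say $E$ is of \emph{finite type} if $-E$ can be reached from $E$ by successive
reflections in pairwise non-proportional vectors $\beta_1,\dots,\beta_m$. We
call these vectors the \emph{positive roots}.
\end{definition}

These are Heckenberger's reflections for the braiding with
$q_{ii}=\zeta^{Q(\alpha_i)}$ and $q_{ij}q_{ji}=\zeta^{\alpha_i\cdot\alpha_j}$,
where $\zeta$ is a primitive $n$-th root of unity. A finite Weyl groupoid in
which no $q_{ii}$ equals $1$ has a longest element \cite{H1,HY}, so it is of
finite type. The reflections treated in \cite{SW} are those with $N=2$
(Dirichlet type) and those with $\alpha\cdot Y\subset\langle a\rangle$ (Kubota
type).

Let $T=Y\otimes\mathbb{G}_m$ and write $y(c)$ for $y\otimes c$. Let $K$ be a local
field containing the $2n$-th roots of unity, with $n$-th power Hilbert symbol
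$(\,,)$. We regard its values as complex numbers, and note that $(c,c)=1$.
Define a bimultiplicative cocycle on $T(K)$, and twisted translations of
functions, by
\[ \sigma(y(c),y'(c'))=(c,c')^{B(y,y')},\qquad
(L_\tau h)(t)=\sigma(\tau,t)^{-1}h(\tau t). \]

Suppose $K$ is nonarchimedean, with integers $\oo$, uniformizer $\varpi$, and
residue field $k$ of order $q\equiv1\bmod 2n$. Let $\psi$ be an additive
character of conductor $\oo$. We call this the \emph{tame} case. It gives
characters $\chi(u)=(\varpi,u)$ of $k^\times$ and $\psi_0(u)=\psi(u/\varpi)$ of
$k$. A function $h$ on $T(K)$ is \emph{admissible} if $h(tu)=\sigma(t,u)h(t)$ for
$u\in T(\oo)$. Let $\delta_y$ be the admissible function supported on
$y(\varpi)T(\oo)$ with $\delta_y(y(\varpi))=1$. For $b\in\Z/n$ put
\[ G(b)=q^{-1}\sum_{u\in k^\times}\chi(u)^b\psi_0(u). \]
Thus $G(0)=-q^{-1}$, and $G(b)G(-b)=q^{-1}$ for $b\ne0$. For $\beta\in Y$ put
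$G_\beta=G(Q(\beta))$ if $Q(\beta)\ne0$, and $G_\beta=-q^{-1/2}$ otherwise.

By a \emph{virtual module} we mean an element $\sum e_i[\gamma_i]$ of the group
ring $\Z[\C^\times]$. Its \emph{value} over the extension $k_e$ of degree $e$ is
$\sum e_i\gamma_i^e$, and these values determine it. The symbol $[\gamma]$ has
\emph{weight} $w$ if $|\gamma|=q^{w/2}$. A bar denotes the ring automorphism that
sends $[\gamma]$ to $[\gamma/|\gamma|^2]$, and so negates weights. By the
Hasse--Davenport relation we may regard $G(b)$ as the virtual module $-[-G(b)]$.
Likewise we regard $q$ as $[q]$. In formulas for functions, a virtual module
stands for its value over $k$.

\begin{theorem}[Sawin \cite{Sawin}]\label{sawin}
For each triple $(k,\chi,\psi_0)$ there are virtual modules $H_y$, zero unless
$y$ is a nonnegative combination of $E$, with the following properties.
\begin{enumerate}
\item[(a)] $H_0=1$, and $H_\beta=G_\beta$ for $\beta\in E$. If $|y|\ge2$, then
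$H_y$ has weights $\le-2$ and is a sum of at most $(2r)^{|y|}$ terms
$\pm[\gamma]$.
\item[(b)] The formation of $H_y$ commutes with extension of $k$. Replacing
$\psi_0(x)$ by $\psi_0(x/u)$ multiplies it by $\chi(u)^{Q(y)}$. Hence in the tame
case
\[ h_E=\sum_y H_y\,\delta_y \]
is an admissible function independent of $\varpi$.
\item[(c)] Let $F=k(t)$, with additive characters given by residues of $dt$.
Then
\[ \sum_{\xi}\ \prod_{p}h_{E,p}(\xi)=\overline{H}_y, \]
where $p$ runs over monic primes and $\xi=\prod_{\beta\in E}\beta(f_\beta)$ runs
over tuples of monic polynomials with $\deg\xi:=\sum\deg(f_\beta)\beta=y$.
\end{enumerate}
\end{theorem}

This is \cite[Theorem 1.1]{Sawin} in a different normalization. Take his matrix
to be $M_{ii}=Q(\alpha_i)+n/2$ and $M_{ij}=\alpha_i\cdot\alpha_j$, after doubling
$n$ and $B$ if $n$ is odd. Then $\prod_ph_{E,p}(\xi)$ is his coefficient times
$\prod G_\beta^{\deg f_\beta}$. The module $H_y$ is the stalk at the origin of the
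intersection complex of a rank one local system on the space of tuples
$(f_\beta)$.

Two of the statements above need a comment. Rescaling $t$ fixes the origin and
twists the local system by a Kummer sheaf, which shows that $H_y=0$ unless
$Q(y)=\sum y_\beta Q(\beta)$. This gives the exponent in (b). The bound on the
number of terms in (a) holds because over $\C$ the stalk is computed by the bar
complex of a Nichols algebra on $r$ generators \cite{KS}. Its dimension is the
same in characteristic $p$ (compare \cite{SW}), since after ordering the roots
the diagonals have a normal crossings resolution over $\Z$, along which the
local system is tame.

Now let $F$ be a number field containing the $2n$-th roots of unity, and let
$\psi$ be a nontrivial character of $\A/F$. Choose a finite set $S$ of places
such that $F_v$ and $\psi_v$ are tame for $v\notin S$ and $\oo_S$ is a principal
ideal domain. Let $\Omega$ be a unitary character of $T(\A)/T(F)$, unramified
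outside $S$. Let $\MM(\Omega)$ be the finite-dimensional space of functions on
$T(F_S)$ such that $\Psi(u^nt)=\Omega_S(u)^{-n}\Psi(t)$ for all $u\in T(F_S)$. For
$s\in\operatorname{Hom}(Y,\C)\cong\C^r$ put $|y(c)|^s=|c|_S^{s(y)}$, and define
\[ Z_E(s,\Psi)=\sum_{\xi\in T(F)/T(\oo_S)^n}\Psi(\xi)\,|\xi|^{-s}
\prod_{v\notin S}h_{E,v}(\xi). \]
This is a sum over $r$-tuples $(c_i)$ of $S$-integers. Admissibility is the usual
twisted multiplicativity of the coefficients. Suppose no $Q(\alpha_i)$ is zero,
and let $g_b$ denote the Gauss sum formed with the $b$-th power of the residue
symbol. If $c_1\cdots c_r$ is squarefree, the coefficient is
\[ \prod_i\frac{g_{Q(\alpha_i)}(c_i)}{|c_i|}\prod_{i<j}
\leg{c_i}{c_j}^{\alpha_i\cdot\alpha_j} \]
up to Hilbert symbols at $S$. By Theorem \ref{sawin}(a) there is an $A>0$,
depending only on $r$, such that the series converges absolutely on
\[ \Lambda_E=\{s:\re s(\beta)>A\text{ for all }\beta\in E\}. \]

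\begin{theorem}\label{main}
\textup{(a)} Let $\alpha\in E$ with $Q(\alpha)\ne0$, and let $E'$ be the
reflection of $E$ in $\alpha$. Then $Z_E(s,\Psi)$ continues meromorphically to
the convex hull of $\Lambda_E\cup\Lambda_{E'}$, and
\[ Z_E(s,\Psi)=Z_{E'}(s,A_\alpha(s)\Psi). \]
Here $A_\alpha(s):\MM(\Omega)\to\MM(\Omega\eta)$ is a linear map that depends
meromorphically on $s(\alpha)$ alone, and $\eta$ is a unitary Jacobi sum
character. They are given by \eqref{A} and \eqref{eta} below.

\textup{(b)} If $E$ is of finite type, then $Z_E(s,\Psi)$ continues
meromorphically to all of $\C^r$. Its poles lie on hyperplanes $s(\beta)=c$, with
$\beta$ a positive root. If $\re c>0$, the pole is simple and $\re c=1/N_\beta$.
\end{theorem}

\section{The Kazhdan--Patterson Operator}\label{sec:local}

From now on $\alpha$, $a$, $N$ and $E'$ are as in the Definition. For any $K$,
with self-dual measure $dc$, put
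\[ I_\alpha=\int_{K^\times}\psi(c)L_{\alpha(c^{-1})}\frac{dc}{|c|},\qquad
\Gamma_\alpha=\int_{K^\times}\psi(c)L_{\alpha(c^{-N})}\frac{dc}{|c|},\qquad
\FF_\alpha=I_\alpha\Gamma_\alpha^{-1}. \]
Suppose a function transforms under $T(K)^n$ by a quasi-character. Then its
translates are finite sums of quasi-characters $\omega$ in the variable $c$. We
interpret the integrals by means of Tate's meromorphic functions
\[ \gamma(\omega)=\int_{K^\times}\psi(c)\omega(c)\,\frac{dc}{|c|}. \]
The operators $L_{\alpha(c^{-N})}$ form a representation of $K^\times$ and commute
with $I_\alpha$. So $\Gamma_\alpha$ is diagonalizable with eigenvalues
$\gamma(\omega)$, and $\FF_\alpha$ is a meromorphic matrix.

In the tame case these operators preserve admissibility. Call a coset
$\lambda=y+\Z\alpha$ a \emph{line}, and write $x$ for the shift
$\delta_y\mapsto\delta_{y+\alpha}$. Then the operators act on $\C(x)\delta_y$,
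linearly over $\C(x^N)$. With $l=l(y)$ and $G_l=G((l+1)a)$, define
\[ b_y=\frac{1+G_l\,x^{l+1}}{1-q^{-1}x^N}\,\delta_y\quad\text{if }l\le N-2,
\qquad b_y=\delta_y\quad\text{if }l=N-1. \]
We expand $b_y$ in powers of $x$. Define $b'_y$ in the same way with $-\alpha$ in
place of $\alpha$, so that it is a series in $x^{-1}$. Finally put
\[ \varepsilon(y)=1\quad\text{if }\alpha\cdot y\in\langle a\rangle,\qquad
\varepsilon(y)=\frac{G(a-\alpha\cdot y)}{G(-N\alpha\cdot y)}\quad\text{otherwise.}
\]
In the second case both Gauss sums are nontrivial. So in all cases
$\varepsilon(y)$ is a single symbol $[\gamma]$ of weight $0$.

\begin{lemma}\label{basis}
The map $y\mapsto y^*$ is a bijection of each line, and
$\FF_\alpha b_y=\varepsilon(y)\,b'_{y^*}$. Moreover
\begin{equation}\label{inverse}
\delta_y=b_y-G_l\,b_{y+(l+1)\alpha}\qquad\text{if }l=l(y)\le N-2.
\end{equation}
\end{lemma}

\begin{proof}
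The integer attached to $y^*$ and $-\alpha$ is again $l(y)$, which gives the
bijection. If $l\le N-2$, then $l(y+(l+1)\alpha)=N-2-l$ and
$G_lG_{N-2-l}=q^{-1}$. This gives \eqref{inverse}.

For $c=\varpi^mu$ with $u$ a unit, the definitions give
$L_{\alpha(c^{-1})}\delta_y=\chi(u)^{-\alpha\cdot y-ma}x^m\delta_y$. If
$\alpha\cdot y\notin\langle a\rangle$, only $m=-1$ contributes to either integral,
and
\[ I_\alpha\delta_y=G(a-\alpha\cdot y)x^{-1}\delta_y,\qquad
\Gamma_\alpha\delta_y=G(-N\alpha\cdot y)x^{-N}\delta_y. \]
This proves the lemma in that case. If $\alpha\cdot y=-la$, then
\begin{equation}\label{PQ}
I_\alpha\delta_y=\left(\frac{(1-q^{-1})x^l}{1-x^N}+G_lx^{-1}\right)\delta_y,\qquad
\Gamma_\alpha\delta_y=\frac{1-q^{-1}x^{-N}}{1-x^N}\,\delta_y.
\end{equation}
For $l=N-1$ we have $G_l=-q^{-1}$, so $\FF_\alpha\delta_y=x^{N-1}\delta_y$. For
$l\le N-2$, apply \eqref{PQ} to $y$ and to $y+(l+1)\alpha$. The result is
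\[ I_\alpha\bigl((1+G_lx^{l+1})\delta_y\bigr)
=\frac{1-q^{-1}x^N}{1-x^N}\,(1+G_lx^{-l-1})\,\delta_{y^*}. \]
Dividing by $1-q^{-1}x^N$ and by the scalar $\Gamma_\alpha$ gives
$\FF_\alpha b_y=b'_{y^*}$.
\end{proof}

Up to normalization, the two terms of $I_\alpha$ in \eqref{PQ} are the
coefficients of \cite[Lemma I.3.3]{KP}, called $P$ and $Q$ in
\cite[Section 7]{ice}. Reflections of Kubota type involve only this case.

Define a character $\eta$ of $Y$ by
\begin{equation}\label{eta}
\eta(\alpha)=1,\qquad \eta(\beta)=\varepsilon(\beta)G_\beta/G_{\beta^*}\quad
(\beta\in E,\ \beta\ne\alpha).
\end{equation}
If $\alpha\cdot\beta\in\langle a\rangle$, then $Q(\beta^*)=Q(\beta)$ and
$\eta(\beta)=1$. Otherwise
\begin{equation}\label{balance}
Q(\beta)+(a-\alpha\cdot\beta)+N\alpha\cdot\beta-Q(\beta^*)=0 .
\end{equation}
Hence $\eta$ does not depend on $\psi_0$. Its values are symbols $[\gamma]$ of
weight $0$. We also regard $\eta$ as an unramified character of $T(K)$.

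\begin{theorem}\label{localfe}
In the tame case, the restriction of $h_E$ to each line is a finite linear
combination of the $b_y$, and $\FF_\alpha h_E=\eta\,h_{E'}$.
\end{theorem}

The proof is in Section \ref{sec:ff}.

\section{Kubota's Dirichlet Series}\label{sec:kubota}

In this section $F$ is either a number field as above, or $k(t)$ with
$S=\{\infty\}$. Put $z=s(\alpha)$. Let $\FF_{\alpha,s}$ be the operator
$|\cdot|^{s}\bigl(\bigotimes_{v\in S}\FF_{\alpha,v}\bigr)|\cdot|^{-s}$ on
$\MM(\Omega)$. It depends only on $z$.

Fix $\xi\in T(F)$. For each $v\notin S$ choose $y_v\in\ord_v(\xi)+\Z\alpha$, with
$y_v=0$ for almost all $v$, and put $h_v=b_{y_v}$. For $\re z$ large define
\[ D(s,\Psi,h)=\sum_{c\in F^\times/\oo_S^{\times n}}
\Psi(\xi\alpha(c))\,|\xi\alpha(c)|^{-s}\prod_{v\notin S}h_v(\xi\alpha(c)). \]
This is $|\xi|^{-s}$ times a function of $z$. The same series formed with the
functions $\FF_\alpha h_v$ converges when $-\re z$ is large.

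\begin{proposition}\label{kubota}
The series $D$ continues to a meromorphic function of $z$ of finite order, and
\[ D(s,\Psi,h)=D(s,\FF_{\alpha,s}\Psi,\FF_\alpha h). \]
In $\re z\ge0$ its poles are simple and have $\re z\in\{0,1/N\}$. If $F$ is a
number field, they are among two points that depend only on $\Omega$ and
$\alpha$. There are no poles in $\re z\geq0$ if
$\alpha\cdot y_v\notin\langle a\rangle$ for some $v$.
\end{proposition}

\begin{proof}
Put $\Phi_v(c)=(L_{\alpha(c)}h_v)(\xi)$ for $v\notin S$, and define $\Phi_S$ in the
same way from $|\cdot|^{-s}\Psi$. By Hilbert reciprocity,
$D=\sum_c\Phi_S(c)\prod_v\Phi_v(c)$. This construction turns $I_\alpha$ and
$\Gamma_\alpha$ into the operators $I$ and $\Gamma$ for the lattice $\Z\alpha$.
Outside a finite set $S'\supset S$ we have $\Phi_v=b_0$.

For $v\notin S$, the function $\Phi_v$ transforms under $\oo_v^{\times N}$ by a
character. This character is nontrivial exactly when
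$\alpha\cdot y_v\notin\langle a\rangle$. After decomposing $\Phi_S$, we may assume
that it is a product of functions $\Phi_v$ that transform under
$F_v^{\times N}$ by quasi-characters. If the product of all these characters is
nontrivial on $\oo_S^{\times N}$, both sides of the functional equation vanish.
Otherwise, since $\oo_S$ is principal, there is a unique Hecke quasi-character
$\nu$ such that
\[ \Phi_v(u^Nc)=\nu_v(u)^{-1}\Phi_v(c). \]
Here $u\in F_v^\times$ if $v\in S$, and $u\in\oo_v^\times$ if $v\notin S$. We have
$|\nu|=|\cdot|^{N\re z}$.

For $v\notin S$ replace $\Phi_v(c)$ by
$\sum_m\nu_v(\varpi)^m\Phi_v(\varpi^{Nm}c)$, which amounts to setting
$x^N=\nu_v(\varpi)$. Then $D$ is a constant times the sum of $\prod_v\Phi_v$ over
$F^\times/F^{\times N}$, and $\Gamma$ acts at each place by the scalar
$\gamma(\nu_v)$.

Take the metaplectic cover of $\mathrm{SL}_2(\A)$ whose torus elements satisfy
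$d(c)d(c')=(c,c')^a\,d(cc')$. Let $n(u)$ be the upper unipotent elements and $w$
the standard Weyl element. Consider genuine functions $\phi=\otimes\phi_v$ with
$\phi(n(u)d(c^N)g)=|c|^N\nu(c)\phi(g)$. Locally put
\[ W\phi(c)=|c|^{-1}\int\phi(d(c)\,w\,n(u))\overline{\psi}(u)\,du,\qquad
M\phi(g)=\int\phi(w\,n(u)g)\,du. \]
We use three local facts.

First, the Steinberg relations give $w\,n(-1/c)\,w=n(c)d(c)\,w\,n(c)$.
Substituting this in the double integral $WM\phi$ shows that
\[ W\phi(c^{-1})=\Phi(c)\ \text{ for all $c$}\qquad\Longrightarrow\qquad
WM\phi=I\Phi. \]

Second, for $v\notin S'$ the normalized spherical vector has
$\Phi=(1+G(a)x)\delta_0=L_v(1,\nu)^{-1}b_0$. The operator $M$ multiplies it by
$L_v(0,\nu)/L_v(1,\nu)$.

Third, at a nonarchimedean place every $\Phi_v$ comes from a section supported on
the big cell. At a complex place the cover splits, and for any given $z$ there
is a $K$-finite section whose Jacquet integral is nonzero there. These integrals
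are entire of finite order.

Choose the sections in this way, and let $\mathcal{E}(\phi)$ be the Eisenstein
series. By the Bruhat decomposition, its $\psi$-th Fourier coefficient is the sum
of $\prod_vW\phi_v$ over $F^\times/F^{\times N}$. This is $D/L^{S'}(1,\nu)$. In the
same way, the coefficient of $\mathcal{E}(M\phi)$ is
\[ \frac{L^{S'}(0,\nu)}{L^{S'}(1,\nu)\,L^{S'}(1,\nu^{-1})}
\sum_c\ \prod_{v\in S'}I\Phi_v(c)\prod_{v\notin S'}b_0'(c). \]
Now $\mathcal{E}(\phi)$ is meromorphic and equals $\mathcal{E}(M\phi)$
\cite[Section II.1]{KP}, \cite[Chapter IV]{MW}. Tate's functional equation reads
$L^{S'}(0,\nu)\prod_{v\in S'}\gamma(\nu_v)=L^{S'}(1,\nu^{-1})$. Together these give
the stated identity.

The constant term of $\mathcal{E}$ is a ratio of Hecke $L$-functions times local
factors. As usual, the Maass--Selberg relations then show that $\mathcal{E}$ has
finite order (compare \cite{Mul}). In $\re z\ge0$ it has at most a simple pole,
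where $\nu=|\cdot|$. The factor $L^{S'}(1,\nu)$ adds at most a simple pole where
$\nu=1$. Neither occurs if $\nu$ is ramified. Over a number field, the
archimedean components of $\nu$ depend only on $\Omega$, $\alpha$ and $z$, so
each of these two conditions holds for at most one $z$, independent of $\xi$
and $h$.
\end{proof}

\section{The Local Functional Equation}\label{sec:ff}

In this section $F=k(t)$, and at a monic prime $p$ we take $\varpi=p$. A
\emph{collection} on the line $\lambda$ is a family $h=(h_p)$ such that:
\begin{itemize}
\item each $h_p$ is a finite combination of functions $b_y$, with $y$ on a line
$\lambda_p$;
\item $h_p=b_0$ for almost all $p$;
\item $\sum_p\deg(p)\lambda_p=\lambda$.
\end{itemize}
Its global series is
\[ Z(h)=\sum_{\xi}\ \prod_ph_p(\xi)\ \delta_{\deg\xi}, \]
where $\xi$ runs over the points of $T(F)$ with monic coordinates. It is a Laurent
series in $x$ times $\delta_y$, for any $y\in\lambda$. Likewise $Z(\FF_\alpha h)$
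is a Laurent series in $x^{-1}$. Applying the bar to the coefficients of $b_y$
gives
\[ \overline{b}_y=\frac{1+qG_l\,x^{l+1}}{1-qx^N}\,\delta_y\quad(l\le N-2),\qquad
\overline{b}_y=\delta_y\quad(l=N-1). \]

\begin{lemma}\label{onepoint}
Suppose $h_p=b_y$ at one prime of degree one, and $h_p=b_0$ at all others. Then
$Z(h)=\overline{b}_y$. The same holds for $b'_y$.
\end{lemma}

\begin{proof}
We may take the prime to be $t$. Put $X=x^N$. First replace $b_y$ by $\delta_y$.
The global series is then $A_y\delta_y$, where
\[ A_y=\prod_{p\ne t}\left(1-\leg{t}{p}^{N\alpha\cdot y}\frac{X^{\deg p}}{|p|}
\right)^{-1}\ \sum_{t\nmid f}\frac{g(f)}{|f|}\leg{t}{f}^{\alpha\cdot y}x^{\deg f}. \]
For $f$ monic of degree $m\ge1$, the Gauss sum $g(f)$ is the sum of
$(R/f)^a\psi_0(R_{m-1})$ over polynomials $R$ of degree less than $m$. Here
$R_{m-1}$ is the coefficient of $t^{m-1}$.

Write $R=cR_1$ with $R_1$ monic, and sum over $f$ first. By reciprocity this is a
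complete sum of the character $(f/R_1)^a(f/t)^{\alpha\cdot y}$ modulo $tR_1$. If
$\alpha\cdot y\notin\langle a\rangle$, the character is never principal. The Euler
product is then the $L$-function of a nontrivial character modulo $t$, so
$A_y=1$.

If $\alpha\cdot y=-la$, the character is principal exactly when $R_1=t^lu^N$ with
$u$ monic. We have
\[ \Pi:=\sum_uX^{\deg u}\prod_{p\mid tu}(1-|p|^{-1})
=\frac{(1-q^{-1})(1-X)}{(1-qX)(1-q^{-1}X)}. \]
The sum over $c$ equals $qG_l$ if $\deg R=m-1$. Otherwise it equals $q-1$ if
$N\mid m$, and $0$ if not. Hence
\[ A_y=\frac{1-q^{-1}X}{1-X}\left(1+qG_lx^{l+1}\,\Pi+\frac{(q-1)X^{j}}{1-X}\,\Pi
\right), \]
with $j=2$ if $l=N-1$ and $j=1$ otherwise. This simplifies to $A_y=1$ for
$l=N-1$. For $l\le N-2$ it simplifies to
\[ A_y=\frac{1-X+(q-1)G_lx^{l+1}}{1-qX}. \]
In this last case, using $G_lG_{N-2-l}=q^{-1}$, we get
\[ Z(h)=\frac{A_y+G_lx^{l+1}A_{y+(l+1)\alpha}}{1-q^{-1}X}\,\delta_y
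=\overline{b}_y. \qedhere \]
\end{proof}

\begin{lemma}\label{manypoints}
For any collection $h$ there are numbers $\rho_y$, almost all zero, such that
\[ Z(h)=\sum_y\rho_y\,\overline{b}_y,\qquad
Z(\FF_\alpha h)=\sum_y\varepsilon(y)\rho_y\,\overline{b}{}'_{y^*}. \]
\end{lemma}

\begin{proof}
We may assume $h_p=b_{y_p}$ for all $p$. Apply Proposition \ref{kubota} with
$\Omega=1$ and $\Psi$ admissible at $\infty$. By reciprocity the summand of $D$ is
invariant under $T(k)$, so the sum reduces to monic elements. The value of $\Psi$
at a monic element depends only on its degree, and it is an arbitrary function of
the degree modulo $nY$. With $x=q^{-z}$, the proposition therefore says that
$Z(h)$ and $Z(\FF_\alpha h)$ are rational and
\[ Z(h)=\mathcal{A}_\lambda Z(\FF_\alpha h). \]
The map $\mathcal{A}_\lambda$ is linear over $\C(x^n)$ and depends only on the line
$\lambda$. Lemmas \ref{basis} and \ref{onepoint} determine it:
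$\mathcal{A}_\lambda(\varepsilon(y)\overline{b}{}'_{y^*})=\overline{b}_y$.

Expand $Z(h)=\sum\rho_y\overline{b}_y$ and
$Z(\FF_\alpha h)=\sum\varepsilon(y)\rho'_y\overline{b}{}'_{y^*}$. For each $y$ we
have shown that $\sum_j\rho_{y+jn\alpha}x^{jn}$ and $\sum_j\rho'_{y+jn\alpha}x^{jn}$
are the expansions at $0$ and at $\infty$ of one rational function. It remains to
see that this function has no poles in $\C^\times$. By \eqref{inverse} and its
analogue for $-\alpha$, the absolute value of any such pole is that of a pole of
$Z(h)$, and also that of a pole of $Z(\FF_\alpha h)$.

Suppose $\alpha\cdot y_p\notin\langle a\rangle$ for some $p$. Then Proposition
\ref{kubota}, applied to $\alpha$ and to $-\alpha$, shows that $Z(h)$ has no poles
in $0<|x|\le1$ and that $Z(\FF_\alpha h)$ has none in $1\le|x|<\infty$.

Otherwise put $P=\prod p^{\,l(y_p)}$, and let $g(P,f)$ be the Gauss sum of order
$N$ with numerator $P$. Comparing prime powers and twisted multiplicativity
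shows that $Z(h)$ is a monomial times Kubota's series
\[ (1-x^N)^{-1}\sum_fg(P,f)\,|f|^{-1}x^{\deg f}. \]
By the theorem of Hoffstein and Patterson \cite{Hof,Pat}, this is a polynomial
divided by $1-qx^N$. In the same way, $Z(\FF_\alpha h)$ has poles only at
$x^N=q$.

In both cases no absolute value is shared, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localfe}]
The statement depends only on $(k,\chi,\psi_0)$, so we may use $F=k(t)$. Write
\[ h_E=\sum_ym_yb_y,\qquad h_{E'}=\sum_ym'_yb'_y, \]
with virtual modules $m_y$ and $m'_y$. By \eqref{inverse}, $m_y$ is either $H_y$
or $H_y-G_lH_{y-(l+1)\alpha}$ for some $l\le N-2$. We will show that on each line
$\lambda$ only finitely many $m_y$ are nonzero, and that
\begin{equation}\label{goal}
\varepsilon(y)\,m_y=\eta(\lambda)\,m'_{y^*}\qquad(y\in\lambda).
\end{equation}
By Lemma \ref{basis}, this is the theorem.

The bases $E\setminus\{\alpha\}$ and $E'\setminus\{-\alpha\}$ have the same image
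in $Y/\Z\alpha$. Both $h_E$ and $h_{E'}$ vanish on a line that has a negative
coordinate. For the other lines we use induction on the sum $|\lambda|$ of the
coordinates, for all finite fields at once.

\emph{The line $\lambda=0$.} We claim that $h_E=b_0$ on this line. The
coefficients agree at $0$ and at $\alpha$. Suppose they agree below $j\alpha$,
where $j\ge2$, and let $\Delta$ be their difference at $j\alpha$. It has weights
$\le-2$. Both systems of coefficients have the local-to-global property, by
Theorem \ref{sawin}(c) and by Lemma \ref{onepoint} with $y=0$. In degree $j$ the
two global sums differ only in the $q$ terms $(t-\theta)^j$ with $\theta\in k$.
Hence $\overline{\Delta}=q\Delta$. The left side has weights $\ge2$ and the right
side has weights $\le0$, so $\Delta=0$. Similarly $h_{E'}=b'_0$ on this line, and
\eqref{goal} holds.

\emph{The recursion.} Let $|\lambda|\ge1$. On this line $m_y$ has weights $\le-2$
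whenever $|y|\ge2$, because $G_l$ and the $H_y$ with $y\neq0$ have weights
$\le-1$. By Theorem \ref{sawin}(c), the series
$\sum_{y\in\lambda}\overline{m}_y\overline{b}_y$ is the sum of the global series
obtained by restricting each $h_{E,p}$ to a line $\lambda_p$, over the finitely
many ways of writing $\lambda=\sum\deg(p)\lambda_p$. There are $q$ ways in which
$\lambda$ is concentrated at a single prime of degree one. By Lemma
\ref{onepoint}, each of them contributes $\sum m_y\overline{b}_y$. Write the sum of
all the other contributions as $\sum\rho_y\overline{b}_y$. Then
\begin{equation}\label{recursion}
\overline{m}_y-q\,m_y=\rho_y.
\end{equation}
This holds over every extension of $k$, so the $\rho_y$ are virtual modules. The
same equation holds for $E'$, with modules $\rho'_y$.

\emph{Lines with $|\lambda|=1$.} Here there are no other contributions, so
$\rho_y=0$. By weights, $m_y=0$ for $|y|\ge2$. If $\beta$ is the element of $E$ on
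$\lambda$, then $h_E=G_\beta b_\beta$ on this line. Similarly
$h_{E'}=G_{\beta^*}b'_{\beta^*}$. Now \eqref{goal} is the definition of $\eta$.

\emph{Lines with $|\lambda|\ge2$.} In each of the other contributions, every
$|\lambda_p|$ is less than $|\lambda|$. By induction the restrictions of the
$h_{E,p}$ form a collection, and $\FF_\alpha$ carries them to the restrictions of
$\eta_ph_{E',p}$. The Hasse--Davenport relation and \eqref{balance} give
$\eta_p=\eta^{\deg p}$, so $\prod_p\eta_p(\lambda_p)=\eta(\lambda)$. Lemma
\ref{manypoints}, applied over every extension of $k$, now shows that
\[ \varepsilon(y)\rho_y=\eta(\lambda)\rho'_{y^*}. \]
In \eqref{recursion}, $\overline{m}_y$ has weights $\ge2$ and $qm_y$ has weights
$\le0$. So $-qm_y$ is the part of $\rho_y$ of weight $\le0$, and likewise for
$E'$. Multiplication by $\varepsilon(y)$ or $\eta(\lambda)$ preserves weights, so
\eqref{goal} follows.

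Finally, on the line $\lambda$ the support of $m$ is bounded below and that of
$m'$ is bounded above. By \eqref{goal}, both are finite.
\end{proof}

The functional equation conjectured in \cite{SW} follows on applying the bar to
\eqref{goal} and using Theorem \ref{sawin}(c).

\begin{corollary}
Let $q\equiv1\bmod 2n$. Let $Z_E^\lambda=\sum_{y\in\lambda}\overline{H}_y\delta_y$ be
the part of Sawin's series over $\mathbb{F}_q(t)$ that lies on the line $\lambda$.
For every reflection, $Z_E^\lambda$ is rational and
$Z_E^\lambda=\eta(\lambda)\,\mathcal{A}_\lambda Z_{E'}^\lambda$. The map
$\mathcal{A}_\lambda$ is given by
$\mathcal{A}_\lambda\overline{b}{}'_{y^*}=\varepsilon(y)^{-1}\overline{b}_y$.
\end{corollary}

\section{Meromorphic Continuation}\label{sec:cont}

We return to a number field $F$ and prove Theorem \ref{main}. Let $g_v(b)$ be the
Gauss sum for the $b$-th power of the residue symbol at $v$. Weil \cite{Weil}
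proved that $v\mapsto\prod_i(-g_v(b_i))^{e_i}$ is a Hecke character, unramified
away from $n$, whenever the $b_i$ are nonzero and $\sum e_ib_i=0$ in $\Z/n$. By
\eqref{balance}, each function $v\mapsto\eta_v(\beta)$ is of this form, up to a
power of the norm. So the $\eta_v$ with $v\notin S$ are the components of a
unitary character $\eta$ of $T(\A)/T(F)$. Put
\begin{equation}\label{A}
A_\alpha(s)\Psi=\eta_S^{-1}\cdot\FF_{\alpha,s}\Psi\ \in\ \MM(\Omega\eta).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Group the terms of $Z_E$ by cosets of $\alpha(F^\times)$, so that
$Z_E=\sum_\xi D_\xi$. Do the same for $Z_{E'}=\sum_\xi D'_\xi$. By Theorem
\ref{localfe}, each $D_\xi$ is a finite combination of the series in Proposition
\ref{kubota}. Since $\prod_{v\notin S}\eta_v=\eta_S^{-1}$ on $T(F)$, those two
results give
\begin{equation}\label{termwise}
D_\xi(s,\Psi)=D'_\xi(s,A_\alpha(s)\Psi).
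\end{equation}

Take $s_1\in\Lambda_E$ and $s_2\in\Lambda_{E'}$ with the same imaginary part.
Consider the strip $s=s_1+u(s_2-s_1)$, $0\le\re u\le1$. These strips cover the
convex hull of $\Lambda_E\cup\Lambda_{E'}$, and $z=s(\alpha)$ is a coordinate on
each of them.

The entries of $A_\alpha(s)$ are built from ratios of Tate's gamma factors at $S$.
So there is a function $P(z)$, the product of a polynomial and a Dirichlet
polynomial, that clears the poles of $A_\alpha(s)$ in the strip. The product
$PA_\alpha$ then grows at most polynomially there. By Proposition \ref{kubota}
and \eqref{termwise}, we may choose $P$ so that it also clears the poles of all
the $D_\xi$ at once.

Each function $e^{z^2}P(z)D_\xi$ is then holomorphic and of finite order in the
strip. On the edge through $s_1$ it is at most a constant times the sum of the
absolute values of the terms of $D_\xi$. On the edge through $s_2$ the same holds
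with $D'_\xi$, by \eqref{termwise}. The constants do not depend on $\xi$, and
both bounds are summable over $\xi$. By the Phragm\'en--Lindel\"of principle,
$\sum_\xi P(z)D_\xi$ converges locally uniformly on the convex hull. This gives
the continuation, and summing \eqref{termwise} gives the functional equation.
\end{proof}

The proof also shows that the poles of $Z_E$ in this region lie over a discrete
set of values of $s(\alpha)$. Those with $\re s(\alpha)>0$ are simple and have
$\re s(\alpha)=1/N$.

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $E=E_0,E_1,\dots,E_m=-E$ be the chain of bases, where $E_j$ is the reflection
of $E_{j-1}$ in $\beta_j$. Let $U_j$ be the convex hull of
$\Lambda_{E_{j-1}}\cup\Lambda_{E_j}$, and let $V_j$ be the convex hull of
$\Lambda_{E_0}\cup\dots\cup\Lambda_{E_j}$. Put
$\Psi_j(s)=A_{\beta_j}(s)\cdots A_{\beta_1}(s)\Psi$.

We show by induction that $Z_E$ continues to $V_j$, that it equals
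$Z_{E_j}(s,\Psi_j(s))$ on $\Lambda_{E_j}$, and that it becomes holomorphic after
multiplication by nonzero entire functions of $s(\beta_1),\dots,s(\beta_j)$.
Assume this for $j-1$. By part (a), $Z_{E_{j-1}}(s,\Psi_{j-1}(s))$ continues to
$U_j$, with poles of the required kind. The set $U_j\cap V_{j-1}$ is convex and
contains $\Lambda_{E_{j-1}}$, so the two functions agree on it. After clearing
poles we have a holomorphic function on the connected tube $U_j\cup V_{j-1}$. By
Bochner's theorem \cite[Theorem 2.5.10]{Hor} it extends to the convex hull, which
is $V_j$.

The set $V_m$ contains $\Lambda_E$ and $\Lambda_{-E}=-\Lambda_E$, so $V_m=\C^r$.
This proves the continuation and the form of the polar hyperplanes.

A hyperplane $s(\beta_j)=c$ meets $U_j$. At a generic point of the intersection,
$\Psi_{j-1}(s)$ is holomorphic, because $\beta_j$ is not proportional to an
earlier root. The last assertion now follows from the remark preceding this
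proof, applied to $E_{j-1}$.
\end{proof}

\section{An Example}\label{sec:example}

Take $n=6$ and $E=\{\alpha_0,\alpha_1,\alpha_2\}$, with
\[ Q(\alpha_i)=3,\qquad\alpha_0\cdot\alpha_1=3,\qquad\alpha_0\cdot\alpha_2=2,\qquad
\alpha_1\cdot\alpha_2=0. \]
Write $k_0k_1k_2$ for $\sum k_i\alpha_i$. One checks from the Definition that
reflecting in the following vectors, from left to right, leads from $E$ to $-E$.
\[ \begin{array}{|c|c|c|c|c|c|c|c|c|c|c|c|}
\hline
\beta&010&001&111&110&322&212&423&211&312&101&100\\
\hline
Q(\beta)&3&3&2&3&3&5&3&4&3&2&3\\
\hline
N_\beta&2&2&3&2&2&6&2&3&2&3&2\\
\hline
\end{array} \]
So $E$ is of finite type. The third reflection is of neither Dirichlet nor Kubota
type, since $Q(111)=2$ and $111\cdot010=3$.

When $N=2$, the functions $b_y$ are the Euler factors $(1-G(a)x)^{-1}$ and $1$,
up to a shift. Also, the sign of a quadratic Gauss sum depends only on the square
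class of its modulus in $F_S^\times$. Take $\Omega=1$ and put $s_i=s(\alpha_i)$.
Then $Z_E$ is a Dirichlet series $\sum_dC_d\,|d|^{-1/2-s_0}$. For squarefree $d$,
the coefficient $C_d$ is a linear combination of products
\[ L^S(\tfrac12+s_1,\chi_d^3\omega_1)\,L^S(\tfrac12+s_2,\chi_d^2\omega_2). \]
Here $\chi_d$ is the sextic character attached to $d$, and the $\omega_i$ lie in a
fixed finite set of ray class characters.

These $L$-functions are regular at $s_1=0$ and $s_2=0$, and so are the other
one-variable series in $s_1$ and in $s_2$. Hence neither hyperplane is polar, and
we may restrict $Z_E$ to the central point. By Theorem \ref{main}, the resulting
Dirichlet series continues to the whole plane in $w=\frac12+s_0$. Its poles in
$\re w>\frac12$ have real parts among
\[ 1,\quad\tfrac56,\quad\tfrac23,\quad\tfrac58,\quad\tfrac7{12}. \]

Two problems are not settled here. To deduce an asymptotic formula over
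squarefree $d$ alone, one would have to sieve out the other terms, and we have
not done this. And when the groupoid is infinite, as it is for the higher
moments, our argument gives all the functional equations, but it continues $Z_E$
only to convex hulls of the regions $\Lambda_{E'}$.

\begin{thebibliography}{99}

\bibitem{BBB} B.~Brubaker, V.~Buciumas, and D.~Bump, \emph{A Yang--Baxter
equation for metaplectic ice}, Commun. Number Theory Phys. \textbf{13} (2019),
101--148.

\bibitem{ice} B.~Brubaker, D.~Bump, G.~Chinta, S.~Friedberg, and P.~E.
Gunnells, \emph{Metaplectic ice}, Multiple Dirichlet series, $L$-functions and
automorphic forms, Progr. Math., vol. 300, Birkh\"auser, 2012, pp.~65--92.

\bibitem{BBCFH} B.~Brubaker, D.~Bump, G.~Chinta, S.~Friedberg, and
J.~Hoffstein, \emph{Weyl group multiple Dirichlet series I}, Proc. Sympos. Pure
Math., vol.~75, Amer. Math. Soc., 2006, pp.~91--114.

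\bibitem{BFH} B.~Brubaker, S.~Friedberg, and J.~Hoffstein, \emph{Cubic twists of
$\mathrm{GL}(2)$ automorphic $L$-functions}, Invent. Math. \textbf{160} (2005),
31--58.

\bibitem{CG} G.~Chinta and P.~E. Gunnells, \emph{Constructing Weyl group
multiple Dirichlet series}, J. Amer. Math. Soc. \textbf{23} (2010), 189--215.

\bibitem{Dia} A.~Diaconu, \emph{Mean square values of Hecke $L$-series formed
with $r$-th order characters}, Invent. Math. \textbf{157} (2004), 635--684.

\bibitem{FHL} S.~Friedberg, J.~Hoffstein, and D.~Lieman, \emph{Double Dirichlet
series and the $n$-th order twists of Hecke $L$-series}, Math. Ann. \textbf{327}
(2003), 315--338.

\bibitem{H1} I.~Heckenberger, \emph{The Weyl groupoid of a Nichols algebra of
diagonal type}, Invent. Math. \textbf{164} (2006), 175--188.

\bibitem{H2} I.~Heckenberger, \emph{Classification of arithmetic root systems},
Adv. Math. \textbf{220} (2009), 59--124.

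\bibitem{HY} I.~Heckenberger and H.~Yamane, \emph{A generalization of Coxeter
groups, root systems, and Matsumoto's theorem}, Math. Z. \textbf{259} (2008),
255--276.

\bibitem{Hof} J.~Hoffstein, \emph{Theta functions on the $n$-fold metaplectic
cover of $\mathrm{SL}(2)$---the function field case}, Invent. Math. \textbf{107}
(1992), 61--86.

\bibitem{Hor} L.~H\"ormander, \emph{An introduction to complex analysis in
several variables}, third ed., North-Holland, 1990.

\bibitem{KS} M.~Kapranov and V.~Schechtman, \emph{Shuffle algebras and perverse
sheaves}, Pure Appl. Math. Q. \textbf{16} (2020), 573--657.

\bibitem{KP} D.~A. Kazhdan and S.~J. Patterson, \emph{Metaplectic forms}, Inst.
Hautes \'Etudes Sci. Publ. Math. \textbf{59} (1984), 35--142.

\bibitem{MW} C.~M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition
and Eisenstein series}, Cambridge University Press, 1995.

\bibitem{Mul} W.~M\"uller, \emph{On the singularities of residual intertwining
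operators}, Geom. Funct. Anal. \textbf{10} (2000), 1118--1170.

\bibitem{Pat} S.~J. Patterson, \emph{Note on a paper of J. Hoffstein}, Glasg.
Math. J. \textbf{49} (2007), 243--255.

\bibitem{Sawin} W.~Sawin, \emph{General multiple Dirichlet series from perverse
sheaves}, J. Number Theory \textbf{262} (2024), 408--453.

\bibitem{SW} W.~Sawin and I.~Whitehead, \emph{Functional equations of axiomatic
multiple Dirichlet series, Weyl groupoids, and quantum algebra},
arXiv:2507.08662.

\bibitem{Weil} A.~Weil, \emph{Jacobi sums as ``Gr\"ossencharaktere''}, Trans.
Amer. Math. Soc. \textbf{73} (1952), 487--495.

\end{thebibliography}

\end{document}
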